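\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

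\begin{center}
{\bf DISCONNECTION OF ARBITRARY SETS AND LARGE FINITE\\ CLUSTERS FOR THE GAUSSIAN FREE FIELD}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Consider the excursion set of the Gaussian free field on $\IZ^d$, $d\ge3$, above a level $\alpha$ smaller than the critical level $h_*$. We show that a finite set $K$ misses the infinite cluster with probability $\exp\{-(\frac12+o(1))(h_*-\alpha)^2\cp(K)\}$, uniformly in $K$, as the mean escape probability of simple random walk from $K$ tends to zero. This condition is also necessary for the formula to hold at all levels. It covers the blow-ups of all compact sets of positive capacity and, when $d=3$, all large connected sets. As an application of the method, we identify the constant in the stretched exponential tail of the volume of a finite cluster for every $\alpha\neq h_*$. It depends on $\alpha$ only through $|\alpha-h_*|$.
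\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In level-set percolation of the Gaussian free field, rare events tend to be produced by a slow deformation of the field over a large region, and their cost is a capacity rather than a surface area. The basic example is disconnection. Sznitman \cite{Szn15} bounded from above and below the probability that a large box is cut off from its surroundings in the supercritical phase. His bounds are now known to match, and have been extended to dilates of regular compact sets. In this article we consider arbitrary finite sets, and determine exactly when the same capacity formula governs their disconnection. The method also gives the sharp tail of the volume of a finite cluster.

\medskip
Let $d\ge3$, and let $\IP$ be the law of the centered Gaussian field $(\varphi_x)_{x\in\IZ^d}$ whose covariance is the Green function $g$ of simple random walk. Write $\cC^\alpha_0$ for the cluster of the origin in $E^{\ge\alpha}=\{x;\ \varphi_x\ge\alpha\}$, and set
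\begin{equation}
\theta(\alpha)=\IP[\,|\cC_0^\alpha|=\infty],\qquad h_*=\sup\{\alpha;\ \theta(\alpha)>0\}.
\end{equation}
By \cite{BLM}, \cite{RS} and \cite{DPR18}, $0<h_*<\infty$. For a finite non-empty $K\subseteq\IZ^d$ we study the event
\begin{equation}
\cD_K^\alpha=\{\text{no infinite cluster of $E^{\ge\alpha}$ meets $K$}\}.
\end{equation}

The known asymptotics concern $K_N=(NA)\cap\IZ^d$, where $A\subseteq(-M,M)^d$ is a compact set with the same Brownian capacity as its interior. For $\alpha<h_*$,
\begin{equation}\label{known}
\lim_N\frac1{N^{d-2}}\log\IP\big[K_N\overset{\ge\alpha}{\nleftrightarrow}\partial B(0,MN)\big]=-\frac1{2d}(h_*-\alpha)^2\cp_{\IR^d}(A).
\end{equation}
For a cube, this combines Theorems 2.1 and 5.5 of \cite{Szn15} with the equality of critical parameters due to Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}. The extension to regular sets is due to Nitzschner \cite{Nit}, and rests on the solidification estimates of Nitzschner and Sznitman \cite{NS}. The upper bound in \cite{Nit} involves the capacity of the interior of $A$, so it is void for a set such as a flat disc. Recently Chiarini, Muirhead and Nitzschner \cite{CMN} treated dilates of smooth domains for a wide class of strongly correlated Gaussian fields.

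\medskip
In terms of the random walk capacity, \eqref{known} suggests the formula
\begin{equation}\label{formula}
\lim_N\frac1{\cp(K_N)}\log\IP[\cD_{K_N}^\alpha]=-\frac12(h_*-\alpha)^2,
\end{equation}
which makes sense for any sequence of sets. Let $e_K(x)$, $x\in K$, be the probability that the walk started at $x$ never returns to $K$, so that $\cp(K)=\sum_xe_K(x)$. The validity of \eqref{formula} turns out to be decided by the \emph{mean escape probability}
\begin{equation}
\delta(K)=\frac1{\cp(K)}\sum_{x\in K}e_K(x)^2 .
\end{equation}
Our main result is Theorem \ref{thm:main}. It states that for $\alpha<h_*$, $\ve>0$ and \emph{every} finite $K$,
\begin{equation}\label{main}
\Big|\log\IP[\cD_K^\alpha]+\frac12(h_*-\alpha)^2\cp(K)\Big|\le\big(\ve+c(\alpha,\ve)\,\delta(K)\big)\cp(K),
\end{equation}
and that for any sequence $(K_N)$,
\begin{equation}\label{iff}
\text{\eqref{formula} holds for all $\alpha<h_*$ if and only if $\delta(K_N)\to0$.}
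\end{equation}
Whatever the value of $\delta(K)$, we also find that $-\log\IP[\cD^\alpha_K]$ lies between two positive multiples of $\cp(K)$ that depend only on $d$ and $\alpha$.

\medskip
Two cases are worked out in Corollary \ref{cor:ex}. The limit in \eqref{known} holds for every compact set $A$, with no enclosing box, when $NA$ is discretized by the lattice points within distance one of it. In dimension three, \eqref{formula} holds for any sequence of connected sets with $|K_N|\to\infty$. On the other hand, \eqref{iff} shows that the formula cannot hold at all levels for line segments when $d\ge4$.

\medskip
We also obtain a strong form of the entropic repulsion that was predicted in \cite{Szn15}, and proved for regular sets in \cite{Nit} and by Chiarini and Nitzschner \cite{CN}. When $\delta(K_N)\to0$, the law $\IP[\,\cdot\,|\,\cD^\alpha_{K_N}]$ has relative entropy $o(\cp(K_N))$ with respect to the free field lowered by $h_*-\alpha$ times the equilibrium potential of $K_N$, see Corollary \ref{cor:ent}.

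\medskip
Our last result concerns finite clusters. Panagiotis and Severo \cite{PS} proved that $\IP[n\le|\cC_0^\alpha|<\infty]\le\exp\{-c(\alpha)n^{(d-2)/d}\}$ for $\alpha\ne h_*$, and left the optimal constant open. We show in Theorem \ref{thm:vol} that for all $\alpha\neq h_*$,
\begin{equation}\label{vol}
\lim_n n^{-\frac{d-2}d}\log\IP[n\le|\cC_0^\alpha|<\infty]=-\kappa(|\alpha-h_*|),
\end{equation}
where, with $v$ ranging over the compactly supported Lipschitz functions on $\IR^d$,
\begin{equation}\label{kappa}
\kappa(a)=\inf\Big\{\frac1{4d}\int|\nabla v|^2dy\,;\ \int\theta\big(h_*+a-v(y)\big)\,dy\ge1\Big\}.
\end{equation}
A symmetry around $h_*$ also appears in the tail of the radius when $d=3$, see \cite{GRS}, and holds exactly for the field on the metric graph, see \cite{DPR22}. Variational problems of the type \eqref{kappa} were introduced by Sznitman for random interlacements, see \cite{Szn23} and the references there. He studied the related question of macroscopic holes in \cite{Szn19}.

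\medskip
We now outline the proof of the upper bound in \eqref{main}. The coarse graining of \cite{Szn15}, \cite{Nit} leads to a union bound over blocking interfaces, which is tied to the existence of a macroscopic scale. We use the Gaussian isoperimetric inequality instead (see \cite{Mui} for another use of Gaussian isoperimetry in this model). It reduces the problem to a lower bound on the Dirichlet energy of any function $f$ such that $\psi-f\in\cD_K^\alpha$, where $\psi$ is a \emph{typical} configuration. Take $h$ slightly below $h_*$ and set $a=h-\alpha$. Then $f$ must exceed $a$ on a set that separates $K$ from infinity inside the infinite cluster of $\{\psi\ge h\}$. If this set were a closed surface, we could reflect $f\wedge a$ about the height $a$ inside the surface. The new function would be at least $a$ on $K$ and have no more energy than $f$, so the energy of $f$ would be at least $a^2\cp(K)$. In reality the surface is porous, and the reflection creates jumps. Hardy's inequality along coordinate lines shows that, among many dyadic scales, there is one at which local averaging removes almost all the cost of these jumps. This step plays the role of the solidification estimates of \cite{NS}. The main input from percolation theory is the theorem of \cite{DGRS}.

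\medskip
The article is organized as follows. Section 1 collects notation and the results that we quote. Section 2 contains the lower bound in \eqref{main} and the necessity of the condition in \eqref{iff}. Section 3 develops the reflection estimate. In Section 4 we prove the upper bound, the main theorem and its corollaries. Section 5 is devoted to \eqref{vol}.

\medskip
Throughout, $c,c',\gamma$ denote positive constants whose value may vary from one occurrence to the next, and numbered constants are fixed. All of them depend only on $d$ and on the parameters shown in parentheses.

\section{Notation and preliminary facts}

This section gathers what we need about potential theory, Gaussian measures, and the off-critical phases of the model.

\medskip
On $\IZ^d$ we write $|x|$ for the sup-norm. Distances, diameters and the closed balls $B(x,r)$ refer to this norm. Paths are nearest neighbor paths, $\partial K$ is the outer boundary of $K$, and $\be_1,\dots,\be_d$ is the canonical basis. For functions on $\IZ^d$ we set $\langle f,f'\rangle=\sum_xf(x)f'(x)$, $|f|_2^2=\langle f,f\rangle$, $\nabla_if(x)=f(x+\be_i)-f(x)$, and $\osc(f,B)=\max_Bf-\min_Bf$. A \emph{vector field} is a family $F=(F_i(x))_{1\le i\le d,\,x\in\IZ^d}$, and
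\[
\|F\|^2=\frac1{2d}\sum_{i,x}F_i(x)^2,\qquad\cE(f,f')=\frac1{2d}\sum_{i,x}\nabla_if(x)\nabla_if'(x).
\]

Let $P_x$ be the law of simple random walk $(X_n)$ started at $x$, and let $H_K$, $\wt H_K$ be its first times $n\ge0$, respectively $n\ge1$, in $K$. The Green function $g(x,y)=g(x-y)$ satisfies (see Section 1.5 of \cite{Law})
\begin{equation}\label{green}
c(1+|x|)^{2-d}\le g(x)\le c'(1+|x|)^{2-d},\qquad|\nabla_ig(x)|\le c'(1+|x|)^{1-d}.
\end{equation}
Let $\cH$ be the space of functions $f$ that tend to $0$ at infinity and have $\|\nabla f\|<\infty$. The Sobolev inequality on $\IZ^d$ gives
\begin{equation}\label{sob}
\big|\{x;\ |f(x)|\ge t\}\big|\le c\,(\|\nabla f\|/t)^{\frac{2d}{d-2}},\quad\text{for $f\in\cH$, $t>0$.}
\end{equation}
If $\mu$ has finite support, then $G\mu=\sum_yg(\cdot,y)\mu(y)$ belongs to $\cH$, and
\begin{equation}\label{gg}
\cE(G\mu,f)=\langle\mu,f\rangle,\quad\text{for $f\in\cH$.}
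\end{equation}
The letter $K$ always denotes a finite non-empty set. Its equilibrium measure is $e_K(x)=P_x[\wt H_K=\infty]1_K(x)$, and $\ov e_K=e_K/\cp(K)$. Its equilibrium potential is $u_K(x)=Ge_K(x)=P_x[H_K<\infty]$. This function minimizes $\|\nabla f\|^2$ among the $f\in\cH$ that are at least $1$ on $K$, and the minimum is $\cp(K)$. By the Cauchy--Schwarz inequality and \eqref{sob} applied to $u_K$,
\begin{equation}\label{deltacap}
c\,\cp(K)^{-\frac2{d-2}}\le\cp(K)/|K|\le\delta(K)\le1 .
\end{equation}

We extend a function $f$ on $\IZ^d$ to a function $\wt f$ on $\IR^d$ by cutting each unit cube into $d!$ simplices according to the order of the coordinates, and interpolating linearly. On each simplex the partial derivatives of $\wt f$ are increments of $f$ along lattice edges, and each edge belongs to $d!$ simplices. Hence
\begin{equation}\label{interp}
\int|\nabla\wt f\,|^2dy=2d\,\|\nabla f\|^2 .
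\end{equation}

\begin{lemma}\label{lem:osc}
For any $f:\IZ^d\to\IR$ and any $\ell:\IZ^d\to\{1,2,\dots\}$,
\[
\sum_z\ell(z)^{-2d}\osc\big(f,B(z,\ell(z))\big)^2\le c\,\|\nabla f\|^2 .
\]
\end{lemma}

\begin{proof}
Two sites of $B(z,\ell)$ are joined in this ball by a self-avoiding path with at most $2d\ell$ steps. So the term of index $z$ is at most $2d\,\ell(z)^{1-2d}\sum_i\sum_{y\in B(z,\ell(z))}\nabla_if(y)^2$. After summation over $z$, the coefficient of $\nabla_if(y)^2$ is at most $2d\sum_z(1\vee|z-y|)^{1-2d}\le c$.
\end{proof}

We turn to the field. Since its covariance tends to zero, $\IP$ is mixing under lattice shifts. Its Cameron--Martin space is $(\cH,\cE)$, and for finitely supported $\mu$,
\begin{equation}\label{CM}
\text{the law of $\varphi+G\mu$ has density $\exp\{\langle\mu,\varphi\rangle-\tfrac12\langle\mu,G\mu\rangle\}$ with respect to $\IP$.}
\end{equation}
We use the Gaussian isoperimetric inequality of Borell and Sudakov--Tsirelson (see \cite{Bor}, or Chapter 4 of \cite{Led}) in the following form. Let $A,\cG$ be events and $t\ge0$. Suppose that $\|\nabla f\|\ge t$ whenever $\psi\in\cG$, $f\in\cH$ and $\psi-f\in A$. Then, with $\Phi$ the standard normal distribution function,
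\begin{equation}\label{iso}
\IP[A]\le1-\Phi\big(\Phi^{-1}(\IP[\cG])+t\big),\quad\text{so that $\IP[A]\le e^{-t^2/2}$ if $\IP[\cG]\ge\tfrac12$.}
\end{equation}

Theorem 1.1 of \cite{DGRS} asserts the following. For $h>h_*$, the origin is joined to distance $k$ in $E^{\ge h}$ with probability at most $\exp\{-c(h)k^{\gamma(h)}\}$. For $h<h_*$, and uniformly in $t\le h$, each of the events
\begin{align*}
{\rm Ex}(k)=\{&E^{\ge t}\cap B(0,k)\text{ has a cluster of diameter at least }k/5\},\\
{\rm Un}(k)=\{&\text{any two clusters of $E^{\ge t}\cap B(0,k)$ of diameter at least $k/10$}\\
&\text{are connected in }E^{\ge t}\cap B(0,2k)\}
\end{align*}
fails with probability at most $\exp\{-c(h)k^{\gamma(h)}\}$.

\medskip
For $t<h_*$, let $\cC^t_\infty$ be the set of sites in infinite clusters of $E^{\ge t}$. Let $R^t(z)$ be the smallest positive integer such that for all $k\ge R^t(z)$,
\begin{equation}\label{R}
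\begin{array}{l}
\text{$B(z,k)$ meets $\cC_\infty^t$, and any two sites of $B(z,k)$ that lie in clusters of $E^{\ge t}$}\\
\text{of diameter at least $k$ are connected in $E^{\ge t}\cap B(z,4k)$.}
\end{array}
\end{equation}
For $z=0$, the first property follows from ${\rm Ex}(2^jk)\cap{\rm Un}(2^jk)$, $j\ge0$, and the second from ${\rm Un}(2k)$. A union bound therefore gives
\begin{equation}\label{Rtail}
\IP[R^t(z)>k]\le c(h)\exp\{-k^{\gamma(h)}\},\quad\text{for $t\le h<h_*$, $z\in\IZ^d$, $k\ge1$.}
\end{equation}
Together with the subcritical estimate, this shows that
\begin{equation}\label{diam}
\IP[k\le\diam\cC_0^\alpha<\infty]\le c(\alpha)\exp\{-k^{\gamma(\alpha)}\},\quad\text{for $\alpha\ne h_*$, $k\geq 1$.}
\end{equation}
Once a level $h<h_*$ is fixed, we let $\pi(z)$ be a site of $\cC^h_\infty$ closest to $z$. Then $|\pi(z)-z|\le R^h(z)$, and $|\pi(z')-z|\le R^h(z)+2$ if $z'$ is a neighbor of $z$. By \eqref{R},
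\begin{equation}\label{pi}
\text{for neighbors $z,z'$, the sites $\pi(z)$, $\pi(z')$ are connected in $E^{\ge h}\cap B(z,12R^h(z))$.}
\end{equation}

\section{A disconnection lower bound for arbitrary sets}

As in Section 2 of \cite{Szn15}, we lower the field until it is subcritical near $K$. For a general set this does not make disconnection likely, because the subcritical region may be thin around some sites of $K$. We close those sites by hand. The resulting bound also shows that sites with a large escape probability make disconnection cheaper than \eqref{formula} predicts at very negative levels.

\begin{theorem}\label{thm:low}
Let $\alpha\le h_*$ and $0<\eta\le1$, and set $b=h_*-\alpha+2\eta$ and $\tau=\eta/b$. For every $K$,
\begin{equation}\label{low}
-\log\IP[\cD_K^\alpha]\le\frac{b^2}2\cp(K)-b\,h_*\sum_{x:\,e_K(x)\ge\tau}e_K(x)+c(\eta)\,\Sigma,
\end{equation}
where $\Sigma=\sum_x\big(1\wedge(e_K(x)/\tau)^2\big)$.
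\end{theorem}

Set $h=h_*+\eta$ and $V=\{u_K\ge1-\tau\}$, a finite set containing $K$. For a configuration $\psi$, let $Z=Z(\psi)$ be the set of $x\in K$ such that either $e_K(x)\ge\tau$, or there is a path from $x$ to $V^c$ all of whose sites, except the first and the last, lie in $\{\psi\ge h\}\setminus K$. Note that $Z$ depends only on the values of $\psi$ outside $K$.

\begin{lemma}\label{lem:Z}
One has $\sum_{x\in K}\IP[x\in Z]^{1/2}\le c(\eta)\,\Sigma$.
\end{lemma}

\begin{proof}
There are at most $\Sigma$ sites with $e_K(x)\ge\tau$. Any other site of $K$ at distance $k$ from $V^c$ belongs to $Z$ with probability at most $c(\eta)\exp\{-k^{\gamma(\eta)}\}$, by \eqref{diam}. It thus suffices to show that, for $k\ge1$, at most $ck^{5d}\Sigma$ sites of $K$ are at distance $k$ from $V^c$.

Let $x$ be such a site, and take $y\notin V$ with $|x-y|=k$. For $x'\in K$ the strong Markov property gives $e_K(x')\ge\tau P_{x'}[H_y<\wt H_K]$. Decomposing at the last visit to $y$ before $H_K$ and reversing time, we also have
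\[
P_y[H_K<\infty,\ X_{H_K}=x']\le g(0)\,P_{x'}[H_y<\wt H_K].
\]
By \eqref{green} we can fix $c_0$ so that the walk from $y$ visits $x$ before leaving $B=B(x,c_0k)$ with probability at least $ck^{2-d}$. On this event $X_{H_K}\in B$. Summing over $x'\in K\cap B$, we get $e_K(B)\ge c\tau k^{2-d}$. So $B$ contains a site $x'$ with $e_K(x')\ge c\tau k^{2-2d}$. There are at most $c'k^{4d}\Sigma$ such sites in all, and each is within distance $c_0k$ of at most $c'k^d$ sites $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $\psi$ have law $\IP$. Define $\psi'$ by replacing the values of $\psi$ on $Z(\psi)$ by independent uniform variables on $[h,h+\eta)$. Then $Z(\psi')=Z(\psi)$. We claim that
\begin{equation}\label{blocked}
\text{no path in $\{\psi'-bu_K\ge\alpha\}$ goes from $K$ to $V^c$.}
\end{equation}
Indeed, stop such a path at its first exit from $V$, and let $x$ be its last site in $K$. At its sites in $V$ we have $\psi'\ge\alpha+b(1-\tau)=h$, so $x\in Z$. But then $\psi'_x-b<h+\eta-b=\alpha$, a contradiction.

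Let $\IQ'$ and $\IQ$ be the laws of $\psi'$ and of $\psi'-bu_K$, and let $H(\cdot|\cdot)$ denote relative entropy. Since $\IQ[\cD^\alpha_K]=1$, Jensen's inequality and \eqref{CM} give
\begin{equation}\label{entr}
-\log\IP[\cD_K^\alpha]\le H(\IQ|\IP)=H(\IQ'|\IP)+\frac{b^2}2\cp(K)-b\,\IE[\langle e_K,\psi'\rangle].
\end{equation}

We first bound $H(\IQ'|\IP)$. Let $S\subseteq K$. Given the values of $\psi$ outside $S$, its restriction to $S$ is Gaussian, with some mean $m^S$ and density $p_S$. The inverse covariance is the restriction to $S\times S$ of the identity minus the transition matrix of the walk, so its eigenvalues are at most $2$. The covariance has diagonal entries at most $g(0)$, and hence determinant at most $g(0)^{|S|}$. Therefore
\[
-\log p_S(\psi'|_S)\le c|S|+\sum_{x\in S}(\psi'_x-m^S_x)^2 .
\]
The event $\{Z=S\}$ is determined by the values outside $S$, and on this event $\frac{d\IQ'}{d\IP}(\psi')=\eta^{-|S|}/p_S(\psi'|_S)$. By the conditional Jensen inequality, $\IE[(m_x^S)^2;\,Z=S]\le\IE[\psi_x^2;\,Z=S]$. Summing over $S$, and using the Cauchy--Schwarz inequality and Lemma \ref{lem:Z}, we find
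\[
H(\IQ'|\IP)\le c(\eta)\sum_{x\in K}\IE[1+\psi_x^2;\ x\in Z]\le c'(\eta)\,\Sigma .
\]

It remains to treat the last term of \eqref{entr}. If $e_K(x)\ge\tau$, then $\psi'_x\ge h_*$. Otherwise $b\,e_K(x)\le\eta$, and since $h\ge0$,
\[
\IE[\psi'_x]=\IE[\psi_x'-\psi_x;\ x\in Z]\ge-c\,\IP[x\in Z]^{1/2}.
\]
A second application of Lemma \ref{lem:Z} yields \eqref{low}.
\end{proof}

\begin{corollary}\label{cor:nec}
If $\delta(K_N)$ does not tend to $0$, there is an $\alpha_0$ such that
\[
\limsup_N\frac1{\cp(K_N)}\log\IP[\cD^\alpha_{K_N}]>-\frac12(h_*-\alpha)^2,\quad\text{for all $\alpha\le\alpha_0$.}
\]
\end{corollary}

\begin{proof}
Let $\nu_N$ be the law of $e_{K_N}(x)$ when $x$ is distributed according to $\ov e_{K_N}$. It is a probability on $[0,1]$ with mean $\delta(K_N)$. Along a subsequence, $\nu_N$ converges weakly to a probability $\nu$ with $p=\nu((0,1])>0$. We apply \eqref{low} with $\eta=1\wedge(ph_*/4)$. Note that $\frac12b^2\le\frac12(h_*-\alpha)^2+2\eta b$, and that $\Sigma/\cp(K_N)=\frac b\eta\int(\frac\tau s\wedge\frac s\tau)\,\nu_N(ds)$. Along the subsequence, the upper limit of $-\log\IP[\cD^\alpha_{K_N}]/\cp(K_N)$ is thus at most
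\[
\frac12(h_*-\alpha)^2+b\Big(2\eta-h_*\,\nu((\tau,1])+c(\eta)\int\Big(\frac\tau s\wedge\frac s\tau\Big)\nu(ds)\Big).
\]
As $\alpha\to-\infty$ we have $\tau\to0$. By dominated convergence the factor of $b$ then tends to $2\eta-ph_*$, which is negative.
\end{proof}

\begin{remark}\label{rem:box}
By \eqref{blocked}, Theorem \ref{thm:low} holds for the smaller event that $K$ is not connected to $\{u_K<1-\tau\}$ in $E^{\ge\alpha}$. So in the setting of \eqref{known} it makes no difference, to leading order, whether one disconnects from infinity or from the boundary of an enclosing box.
\end{remark}

\section{A reflection estimate}

This section is deterministic. We change the sign of a non-negative function $q$ across the boundary of a set $U$, assuming only that $q$ has a zero near each boundary site. Proposition \ref{prop:refl} says that, after averaging at a well chosen scale, the gradient has barely increased. We then explain how disconnection produces such a situation.

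\medskip
For $U\subseteq\IZ^d$ we set $\sigma_U=1_U-1_{U^c}$, and we let $\Gamma_U$ be the set of endpoints of the edges between $U$ and $U^c$. For an integer $r\ge1$ we write $M_rf(x)=r^{-d}\sum_{y\in[0,r)^d}f(x+y)$.

\begin{proposition}\label{prop:refl}
Consider $U\subseteq\IZ^d$, a function $q:\IZ^d\to[0,\infty)$ with $\|\nabla q\|<\infty$, and $\rho:\IZ^d\to\{1,2,\dots\}$. Assume that
\begin{equation}\label{zero}
\text{$q$ has a zero in $B(z,\rho(z))$, for each $z\in\Gamma_U$.}
\end{equation}
Given an integer $J\ge1$, set
\begin{equation}\label{w}
w(x)=\max_{J\le j<2J}\ 2^{-j/2}\max_{z\in B(x,2^j)}\rho(z)^d .
\end{equation}
Then there are $r\in\{2^j;\ J\le j<2J\}$ and non-negative vector fields $F,F'$ such that
\begin{gather}
|\nabla_iM_r(\sigma_Uq)(x)|\le F_i(x)+w(x)F'_i(x),\quad\text{for all $i$ and $x$,}\label{refl1}\\
\|F\|\le(1+5J^{-1/2})\|\nabla q\|,\qquad\|F'\|\le c\,\|\nabla q\|.\label{refl2}
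\end{gather}
\end{proposition}

\begin{proof}
Write $\nabla_i^rf(x)=r^{-1}(f(x+r\be_i)-f(x))$, and let $M_r^if(x)$ be the average of $f(x+y)$ over the $y\in[0,r)^d$ with $y_i=0$. Then $M_r^i$ is a contraction for $|\cdot|_2$, and
\begin{equation}\label{tele}
\nabla_iM_r=M_r^i\nabla_i^r,\qquad\|\nabla^rq\|\le\|\nabla q\|.
\end{equation}
Let $t_i(x)=\inf\{k\ge0;\ x+k\be_i\in\Gamma_U\}$, and define
\[
S_i(x)=\frac1{t_i(x)}\sum_{0\le k<t_i(x)}|\nabla_iq(x+k\be_i)|\ \text{ if $0<t_i(x)<\infty$},\qquad S_i(x)=0\ \text{ otherwise.}
\]
If $\sigma_U$ takes the same value at $x$ and $x+r\be_i$, then $|\nabla_i^r(\sigma_Uq)(x)|=|\nabla_i^rq(x)|$. If not, then $t_i(x)<r$, and
\[
|\nabla_i^r(\sigma_Uq)(x)|\le|\nabla_i^rq(x)|+\frac{2q(x)}r,\qquad q(x)\le t_i(x)S_i(x)+q(x+t_i(x)\be_i).
\]
Setting $S_i^r(x)=r^{-1}t_i(x)S_i(x)$ if $t_i(x)<r$, and $S_i^r(x)=0$ otherwise, we have in both cases
\begin{equation}\label{three}
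|\nabla_i^r(\sigma_Uq)(x)|\le|\nabla_i^rq(x)|+2S_i^r(x)+\frac2r\max_{0\le k<r}(q1_{\Gamma_U})(x+k\be_i).
\end{equation}

We choose $r$ so that the middle term is small. Recall Hardy's inequality $\sum_{t\le T}(\frac1t\sum_{k\le t}a_k)^2\le4\sum_{k\le T}a_k^2$, valid for $T\le\infty$, see Theorem 326 of \cite{HLP}. For each $i$ and each $z\in\Gamma_U$, apply it to $a_k=|\nabla_iq(z-k\be_i)|$, where $k$ runs from $1$ for as long as $z-k\be_i$ stays outside $\Gamma_U$. For given $i$ these stretches are disjoint, and they cover the support of $S_i$. Hence $\|S\|\le2\|\nabla q\|$. For any $t\ge0$, the sum of $(t/r)^2$ over the powers of two $r>t$ is at most $4/3$. Therefore
\[
\sum_{J\le j<2J}\|S^{2^j}\|^2\le\frac43\|S\|^2\le\frac{16}3\|\nabla q\|^2,
\]
and we can fix $r=2^j$ in this range with $2\|S^r\|\le5J^{-1/2}\|\nabla q\|$.

For the last term of \eqref{three}, set $m=\rho^{-d}q1_{\Gamma_U}$. By \eqref{zero} and Lemma \ref{lem:osc}, $|m|_2\le c\|\nabla q\|$. The function $m_i(x)=(\frac1r\sum_{0\le k<r}m(x+k\be_i)^2)^{1/2}$ has the same $\ell^2$-norm as $m$, and the last term of \eqref{three} is at most
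\[
2\,m_i(x)\ r^{-1/2}\max_{0\le k<r}\rho(x+k\be_i)^d .
\]
We now apply $M_r^i$ to \eqref{three}. In view of \eqref{tele}, the claims hold with $F_i=M_r^i(|\nabla_i^rq|+2S_i^r)$ and $F_i'=2M_r^im_i$.
\end{proof}

In the applications we are given levels $\alpha<h<h_*$, a configuration $\psi$, a function $f\in\cH$, and a finite set $O$ which is a union of clusters of $\{\psi-f\ge\alpha\}$. The objects $E^{\ge t}$, $\cC_\infty^t$, $R^t$ and $\pi$ will then always refer to $\psi$. We set $q=(h-\alpha-f)_+$, and note that $\|\nabla q\|\le\|\nabla f\|$. At a site of $E^{\ge h}$ where $q>0$ one has $\psi-f>\alpha$. Hence
\begin{equation}\label{stay}
\text{a path in $E^{\ge h}\cap\{q>0\}$ that meets $O$ is contained in $O$.}
\end{equation}
By \eqref{pi}, it follows that for neighbors $z,z'$,
\begin{equation}\label{porous}
\text{if exactly one of $\pi(z),\pi(z')$ lies in $O$, then $q$ has a zero in $B(z,12R^h(z))$.}
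\end{equation}
For a finite set $U$, we define the \emph{reflection} of $f$ in $U$ as
\begin{equation}\label{hat}
\wh f=h-\alpha+\sigma_Uq .
\end{equation}
It equals $f\wedge(h-\alpha)$ outside $U$, so it belongs to $\cH$, and $\nabla M_r\wh f=\nabla M_r(\sigma_Uq)$.

\section{A disconnection upper bound for arbitrary sets}

In this section we prove the upper bound, Theorem \ref{thm:up}, and deduce the main Theorem \ref{thm:main}. The idea is to test the reflected function against the equilibrium measure of $K$. Disconnection only constrains the sites of $K$ that belong to the infinite cluster, so we must first restrict the measure to these sites. When $\delta(K)$ is small, this restriction hardly affects the shape of its potential.

\medskip
Fix $h<h_*$ and an integer $J\ge1$. Let $w$ be as in \eqref{w} with $\rho=12R^h$, and set
\[
\mu=\theta(h)^{-1}e_K1_{\cC^h_\infty},\qquad\ell(x)=8\cdot4^J+4R^h(x),\qquad I(x)=\sum_y(1+|x-y|)^{1-d}e_K(y).
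\]
The function $I$ is not random. All errors will be expressed through the random variables
\[
Y_1=\frac{\|\nabla(G\mu-u_K)\|}{\sqrt{\cp(K)}},\qquad Y_2=\frac{|wI|_2+|\ell^de_K|_2}{\sqrt{\cp(K)}} .
\]

\begin{lemma}\label{lem:Y}
There is a sequence $\omega_k\to0$, depending only on $d$ and $h$, such that for all $K$ and $k\ge1$,
\[
\IE[Y_1^2]\le\omega_k+c(h)k^d\delta(K),\qquad\IE[Y_2^2]\le c(h)2^{-J/2}+c(h,J)\,\delta(K).
\]
\end{lemma}

\begin{proof}
By \eqref{gg},
\[
\cp(K)\,\IE[Y_1^2]=\theta(h)^{-2}\sum_{x,y}e_K(x)e_K(y)g(x,y)\,{\rm cov}\big(1_{\cC^h_\infty}(x),1_{\cC^h_\infty}(y)\big).
\]
The covariance tends to $0$ as $|x-y|\to\infty$, because $\IP$ is mixing. Since $\langle e_K,Ge_K\rangle=\cp(K)$, the pairs with $|x-y|>k$ contribute at most $\omega_k\cp(K)$, with $\omega_k\to0$. The other pairs contribute at most $c(h)k^d|e_K|_2^2$. This proves the first bound.

Since $d\ge3$, we have $\sum_x(1+|x-y|)^{1-d}(1+|x-y'|)^{1-d}\le c(1+|y-y'|)^{2-d}$. So $|I|_2^2\le c\cp(K)$, by \eqref{green}. By \eqref{Rtail}, $R^h(0)$ has moments of all orders. Hence
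\[
\IE\Big[\max_{B(x,r)}\rho^{2d}\Big]\le\big(|B(0,r)|\,\IE[\rho(0)^{4d^2}]\big)^{\frac1{2d}}\le c(h)\,r^{1/2},
\]
and $\IE[w(x)^2]\le c(h)2^{-J/2}$. Likewise $\IE[\ell(x)^{2d}]\le c(h,J)$. The second bound follows.
\end{proof}

\begin{proposition}\label{prop:energy}
For $\IP$-almost every $\psi$ the following holds. Let $\alpha<h$ and $f\in\cH$ be such that $\psi-f\in\cD^\alpha_K$. Then, with $a=h-\alpha$ and $q=(a-f)_+$,
\begin{equation}\label{energy}
\langle\mu,a+q\rangle\le\big((1+Y_1)(1+5J^{-1/2})+c_1(h)Y_2\big)\sqrt{\cp(K)}\ \|\nabla f\|.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Rtail} we may assume that $R^h(z)$ is finite for all $z$, and at most $|z|/2$ for all but finitely many $z$. Let $O$ be the union of the clusters of $\{\psi-f\ge\alpha\}$ that meet $K$. This set is finite, and therefore so is $U=\pi^{-1}(O)$. By \eqref{porous}, Proposition \ref{prop:refl} applies with $\rho=12R^h$. It provides $r\le4^J$ and $F,F'$. Let $\wh f$ be as in \eqref{hat}. By \eqref{green} we have the deterministic bound $|\nabla_iG\mu|\le c(h)I$. So \eqref{gg}, \eqref{refl1} and \eqref{refl2} give
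\begin{equation}\label{up1}
\begin{split}
\langle\mu,M_r\wh f\,\rangle&=\cE(G\mu,M_r\wh f\,)\le\|\nabla G\mu\|\,\|F\|+c(h)\,|wI|_2\,\|F'\|\\
&\le\big((1+Y_1)(1+5J^{-1/2})+c(h)Y_2\big)\sqrt{\cp(K)}\ \|\nabla f\|.
\end{split}
\end{equation}

To bound the left-hand side from below, write $\Delta(x)=\osc(q,B(x,\ell(x)))$. We claim that
\begin{equation}\label{up2}
\wh f(y)\ge a+q(x)-2\Delta(x),\quad\text{for $x\in K\cap\cC^h_\infty$ and $y\in B(x,r)$.}
\end{equation}
If $q$ has a zero in $B(x,\ell(x))$, then $q(x)$ and $q(y)$ are at most $\Delta(x)$, and \eqref{up2} follows from $\wh f\ge a-q$. Suppose now that $q>0$ on this ball. Then $\psi_x-f(x)>\alpha$, so $x\in O$. Since $x\in\cC_\infty^h$, we have $|\pi(y)-y|\le r$. By \eqref{R} with $k=\ell(x)/4$, the sites $x$ and $\pi(y)$ are connected in $E^{\ge h}\cap B(x,\ell(x))$. By \eqref{stay}, $\pi(y)\in O$. Thus $y\in U$ and $\wh f(y)=a+q(y)$, which again gives \eqref{up2}.

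Consequently $\langle\mu,a+q\rangle\le\langle\mu,M_r\wh f\,\rangle+2\langle\mu,\Delta\rangle$. By Lemma \ref{lem:osc},
\[
\langle\mu,\Delta\rangle\le c(h)\,|\ell^de_K|_2\,|\ell^{-d}\Delta|_2\le c'(h)\,Y_2\sqrt{\cp(K)}\ \|\nabla f\|,
\]
and \eqref{energy} follows from \eqref{up1}.
\end{proof}

\begin{theorem}\label{thm:up}
Let $h<h_*$ and $0<\ve<1$. There is $\delta_0=\delta_0(h,\ve)>0$ such that, when $\delta(K)\le\delta_0$, $\alpha<h$ and $t\ge0$,
\begin{align}
\IP[\cD_K^\alpha]&\le\exp\Big\{-\frac{1-\ve}2(h-\alpha)^2\cp(K)\Big\},\label{upA}\\
\IP\big[\cD_K^\alpha,\ \langle\ov e_K,\varphi\rangle\ge\alpha-h+t+\ve\big]&\le\exp\Big\{-\frac{1-\ve}2(h-\alpha+t)^2\cp(K)\Big\}.\label{upB}
\end{align}
Moreover, for every $\alpha<h_*$ and every $K$,
\begin{equation}\label{upC}
\IP[\cD_K^\alpha]\le\exp\{-c(\alpha)\cp(K)\}.
\end{equation}
\end{theorem}

\begin{proof}
Set $\eta=\ve/12$. Let $\cG$ be the set of $\psi$ outside the null set of Proposition \ref{prop:energy} for which
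\[
Y_1\le\eta,\qquad(1+Y_1)(1+5J^{-1/2})+c_1(h)Y_2\le1+3\eta,\qquad\langle\ov e_K,\psi\rangle\le\ve .
\]
The variance of $\langle\ov e_K,\psi\rangle$ is $1/\cp(K)$, which is small when $\delta(K)$ is small, by \eqref{deltacap}. Using Lemma \ref{lem:Y}, we choose $J$ and $k$ large, and then $\delta_0$ small, so that $\IP[\cG]\ge\frac12$ whenever $\delta(K)\le\delta_0$.

Let $\psi\in\cG$ and $f\in\cH$ with $\psi-f\in\cD_K^\alpha$. On $K$ we have $a+q=2au_K-f\wedge a$. So by \eqref{gg},
\[
\langle e_K-\mu,a+q\rangle=\cE(u_K-G\mu,\,2au_K-f\wedge a)\le\eta\sqrt{\cp(K)}\,\big(2a\sqrt{\cp(K)}+\|\nabla f\|\big).
\]
We add this to \eqref{energy} and use $a\cp(K)\le\langle e_K,a+q\rangle$. The result is
\[
\|\nabla f\|\ge\frac{1-2\eta}{1+4\eta}\,\langle\ov e_K,a+q\rangle\sqrt{\cp(K)}\ge\big(a+\langle\ov e_K,q\rangle\big)\sqrt{(1-\ve)\cp(K)} .
\]
Since $q\ge0$, \eqref{upA} follows from \eqref{iso}. If in addition $\langle\ov e_K,\psi-f\rangle\ge-a+t+\ve$, then $\langle\ov e_K,q\rangle\ge a-\langle\ov e_K,f\rangle\ge t$. This gives \eqref{upB} in the same way.

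For \eqref{upC}, take $h=\frac12(\alpha+h_*)$ and $J=k=1$. The mass $\mu(K)$ has mean $\cp(K)$ and is at most $\cp(K)/\theta(h)$. So $\mu(K)\ge\frac12\cp(K)$ with probability at least $\theta(h)/2$. As $\delta(K)\le1$, Lemma \ref{lem:Y} shows that, with probability at least $\theta(h)/4$, this inequality holds together with $Y_1+Y_2\le c(h)$. For such $\psi$, \eqref{energy} gives $\|\nabla f\|\ge c(\alpha)\sqrt{\cp(K)}$. Now \eqref{iso} proves \eqref{upC} when $\cp(K)\ge c'(\alpha)$. For the remaining sets we use $\IP[\cD_K^\alpha]\le1-\theta(\alpha)$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\alpha<h_*$ and $\ve>0$. Every finite non-empty $K\subseteq\IZ^d$ satisfies \eqref{main}, as well as
\begin{equation}\label{order}
c(\alpha)\cp(K)\le-\log\IP[\cD_K^\alpha]\le c'(\alpha)\cp(K).
\end{equation}
A sequence $(K_N)$ satisfies \eqref{formula} for all $\alpha<h_*$ if $\delta(K_N)\to0$. Otherwise \eqref{formula} fails for all sufficiently negative $\alpha$.
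\end{theorem}

\begin{proof}
In \eqref{low} we have $\Sigma\le\tau^{-2}\delta(K)\cp(K)$, and the middle term is non-positive. Taking $\eta$ small gives the lower bound on $\IP[\cD^\alpha_K]$ in \eqref{main}. The upper bound follows from \eqref{upA}, applied with $h$ close to $h_*$ and a small enough $\ve$, when $\delta(K)\le\delta_0$. It is trivial when $\delta(K)>\delta_0$, provided $c(\alpha,\ve)\ge(h_*-\alpha)^2/\delta_0$. Next, \eqref{order} follows from \eqref{upC}, \eqref{main} and $\delta(K)\le1$. The last two assertions follow from \eqref{main} and Corollary \ref{cor:nec}.
\end{proof}

\begin{corollary}\label{cor:ex}
Let $\alpha<h_*$.

\smallskip\noindent
{\rm i)} Let $A\subseteq\IR^d$ be any non-empty compact set, and let $K_N$ be the set of sites within sup-distance $1$ of $NA$. Then
\[
\lim_N\frac1{N^{d-2}}\log\IP[\cD^\alpha_{K_N}]=-\frac1{2d}(h_*-\alpha)^2\cp_{\IR^d}(A).
\]
{\rm ii)} If $d=3$, then \eqref{formula} holds for every sequence of connected sets with $|K_N|\to\infty$.
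\end{corollary}

\begin{proof}
i) For any $K$, write $K^+=K\cup\partial K$ and $f=u_{K^+}-u_K$. Then $f$ vanishes on $K$, and for $x\in K$, $e_K(x)$ is the average of $f$ over the neighbors of $x$. By the Cauchy--Schwarz inequality and \eqref{gg},
\begin{equation}\label{plus}
|e_K|_2^2\le\|\nabla f\|^2=\cp(K^+)-\cp(K).
\end{equation}
Recall that $\cp_{\IR^d}(A)$ is the infimum of $\frac12\int|\nabla v|^2$ over the smooth compactly supported $v$ that are at least $1$ near $A$. The test functions $v(\cdot/N)$ show that $\limsup_NN^{2-d}\cp(K_N^+)\le\frac1d\cp_{\IR^d}(A)$. On the other hand, $\wt u_{K_N}$ equals $1$ near $NA$ and tends to $0$ at infinity. After truncation and mollification, \eqref{interp} gives $N^{2-d}\cp(K_N)\ge\frac1d\cp_{\IR^d}(A)$. So both $N^{2-d}\cp(K_N)$ and $N^{2-d}\cp(K_N^+)$ tend to $\frac1d\cp_{\IR^d}(A)$. If this limit is positive, then $\delta(K_N)\to0$ by \eqref{plus}, and \eqref{formula} applies. If it is zero, we use \eqref{order}.

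\smallskip
ii) It suffices to show that $\max_xe_{K_N}(x)\to0$. If this fails, then by translation and diagonal extraction there is an infinite self-avoiding path from the origin, with range $\Pi$, such that $P_0[\wt H_\Pi=\infty]>0$. Pick one site of $\Pi$ of each norm in $[2^k,2^{k+1})$. By \eqref{green}, the counting measure on these sites has potential at most $ck$ at each of them. So the part of $\Pi$ in this annulus has capacity at least $c2^k/k$. As $\sum1/k=\infty$, Wiener's test (see Section 2.2 of \cite{Law}) shows that the walk visits $\Pi$ infinitely often almost surely, a contradiction.
\end{proof}

\begin{corollary}\label{cor:ent}
Assume that $\delta(K_N)\to0$ and $a_*=h_*-\alpha>0$. Let $\IQ_N=\IP[\,\cdot\,|\,\cD^\alpha_{K_N}]$, and let $\IP_N$ be the law of $\varphi-a_*u_{K_N}$ under $\IP$. Then for all $t>0$,
\begin{equation}\label{pin}
\limsup_N\frac1{\cp(K_N)}\log\IQ_N\big[\,|\langle\ov e_{K_N},\varphi\rangle+a_*|\ge t\big]\le-a_*t-\frac{t^2}2 ,
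\end{equation}
and $H(\IQ_N|\IP_N)=o(\cp(K_N))$.
\end{corollary}

\begin{proof}
Under $\IP$, $\xi_N=\langle\ov e_{K_N},\varphi\rangle$ is a centered Gaussian variable with variance $1/\cp(K_N)$, which tends to $0$ by \eqref{deltacap}. We bound $\IP[\xi_N\le-a_*-t]$ by the Gaussian tail. We bound $\IP[\cD^\alpha_{K_N},\xi_N\ge-a_*+t]$ by \eqref{upB}, with $h$ close to $h_*$ and $\ve$ small. Dividing by $\IP[\cD^\alpha_{K_N}]$ and using \eqref{formula}, we get \eqref{pin}.

For large $N$ we also have $\IQ_N[|\xi_N|\ge s]\le2\exp\{-\frac12(s^2-(a_*+1)^2)\cp(K_N)\}$ for all $s\ge 0$. Hence $E^{\IQ_N}[\xi_N]\to-a_*$. By \eqref{CM} and \eqref{formula},
\[
\frac{H(\IQ_N|\IP_N)}{\cp(K_N)}=-\frac{\log\IP[\cD^\alpha_{K_N}]}{\cp(K_N)}+a_*E^{\IQ_N}[\xi_N]+\frac{a_*^2}2\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{remark}
1) Some thickening is needed in Corollary \ref{cor:ex} i), since $(NA)\cap\IZ^d$ can be empty for all $N$ while $A$ has positive capacity.

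\smallskip\noindent
2) When $d\ge4$, the Green function is summable along a line, so a segment $K$ satisfies $\cp(K)\ge c|K|$. Then $\delta(K)\ge c$ by \eqref{deltacap}, and Corollary \ref{cor:ex} ii) is false in these dimensions.

\smallskip\noindent
3) We do not obtain a rate of convergence in \eqref{formula}. With our proof, a rate would require control of the constants in \eqref{Rtail} and \eqref{diam} near $h_*$.
\end{remark}

\section{An application to the volume of finite clusters}

We now prove \eqref{vol}. In the subcritical phase a large cluster is created by raising the field. In the supercritical phase the field must be lowered to the critical level along a shell, and raised again inside it. The reflection of Section 3 turns the second profile into the first, which explains why the two costs agree.

\begin{theorem}\label{thm:vol}
For every $\alpha\ne h_*$ one has $0<\kappa(|\alpha-h_*|)<\infty$, and
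\[
\lim_n n^{-\frac{d-2}d}\log\IP[n\le|\cC_0^\alpha|<\infty]=-\kappa(|\alpha-h_*|).
\]
\end{theorem}

In this section $a=|\alpha-h_*|$ and $\kappa=\kappa(a)$. Clearly $\kappa<\infty$. The constraint in \eqref{kappa} forces $\{v\ge a\}$ to have volume at least $1$, so $\kappa>0$ by the Sobolev inequality. By scaling, every compactly supported Lipschitz function $v$ satisfies
\begin{equation}\label{scaling}
\frac1{4d}\int|\nabla v|^2\ge\kappa\,\Big(\int\theta(h_*+a-v)\Big)^{\frac{d-2}d}.
\end{equation}
We write $N=n^{1/d}$ and introduce the scales
\begin{equation}
L=\big\lceil e^{\sqrt{\log N}}\,\big\rceil,\qquad J=\Big\lfloor\frac{\log_2N}{8d}\Big\rfloor,\qquad\ell=\lfloor N^{\frac1{2d}}\rfloor,\qquad\zeta=N^{-1/4}.
\end{equation}
Thus every power of $L$ is $o(2^J)$, and $4^J=o(\ell)$. By \eqref{diam} we can fix $\beta\ge2$ so that for large $N$,
\begin{equation}\label{confine}
\IP[N^\beta\le\diam\cC_0^\alpha<\infty]\le e^{-N^{d-1}}.
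\end{equation}
We set $\Lambda=B(0,2N^\beta)$. A \emph{tile} is a set $B=\ov B\cap\IZ^d$, where $\ov B=2^J(z+[0,1)^d)$ and $z\in\IZ^d$. A site $x$ is \emph{$t$-long} if it lies in a cluster of $E^{\ge t}$ of diameter at least $L$. This is an increasing event that depends only on the field in $B(x,L)$. We denote by $\lambda_B(t)$ the proportion of $t$-long sites in $B$.

\medskip
Fix $0<\ve<a/10$, and set $h=h_*-\ve$ and $T=(h+\zeta\IZ)\cap[-2N,h]$. The map $\pi$ refers to this level $h$. Let $\cG_N$ be the set of configurations $\psi$ with the following properties:
\begin{itemize}
\item[(G1)] $\psi>-N$ on $\Lambda$, and no site of $\Lambda$ is $(h_*+\ve)$-long.
\item[(G2)] For all $x\in\Lambda$ and $t\in T$, $R^t(x)\le L$, and $B(x,L^3)$ contains fewer than $L$ sites where $t-2\zeta\le\psi<t$.
\item[(G3)] For all tiles $B\subseteq\Lambda$ and all $t\in\IR$, $\ \theta(t+\ve)-\ve\le\lambda_B(t)\le\theta(t-\ve)+\ve$.
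\end{itemize}

\begin{lemma}\label{lem:good}
$\IP[\cG_N]\to1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
The sets $\Lambda$ and $T$ have polynomial size in $N$. So (G1) and the first half of (G2) follow from the Gaussian tail, \eqref{diam} and \eqref{Rtail}. Given all other coordinates, $\varphi_x$ is Gaussian with variance $1$. Hence $L$ given sites all have values in a given interval of length $2\zeta$ with probability at most $\zeta^L$. Since $(|B(0,L^3)|\,\zeta)^L\le N^{-L/5}$ for large $N$, the second half of (G2) follows.

The functions $\lambda_B$ and $\theta$ are non-increasing, $\theta$ vanishes above $h_*$, and $\theta(t)\to1$ as $t\to-\infty$. It is therefore enough to prove (G3) for one fixed $t$, with $\ve'=\ve/2$ in place of $\ve$. Fix a tile $B$. By the ergodic theorem, and since $L\to\infty$, $\lambda_B(t')$ tends to $\theta(t')$ in probability for every $t'$. So for large $N$, the event that $|\lambda_B(t')-\theta(t')|\le\ve'/2$ for both $t'=t\pm\ve'$ has probability at least $\frac12$. Suppose that $\psi$ is in this event, and that $\psi-f$ violates one of the two inequalities at level $t$. Then at least $\ve'|B|/2$ sites are within distance $L$ of $\{|f|>\ve'\}$. By \eqref{sob}, $\|\nabla f\|^2\ge c(\ve)(2^J/L)^{d-2}$. By \eqref{iso}, the probability of a violation in $B$ decays faster than any power of $N$.
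\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:vol}]
Let $\psi\in\cG_N$ and $f\in\cH$. Suppose that the cluster $O$ of the origin in $\{\psi-f\ge\alpha\}$ has at least $N^d$ sites and is contained in $B(0,N^\beta)$. We will show that for small $\ve$ and large $N$, uniformly in $\psi$ and $f$,
\begin{equation}\label{goal}
\tfrac12\|\nabla f\|^2\ge(\kappa-c(\alpha)\ve)N^{d-2}.
\end{equation}
The upper bound then follows from \eqref{iso}, \eqref{confine} and Lemma \ref{lem:good}, on letting $\ve\to0$. In proving \eqref{goal} we may assume that $\frac12\|\nabla f\|^2\le\kappa N^{d-2}$.

\medskip
We first define a function $u\in\cH$. If $\alpha>h_*$, we take $u=-f$. If $\alpha<h_*$, we let $q=(h-\alpha-f)_+$ and $U=\{z\in\Lambda;\ \pi(z)\in O\}$. By (G2), $U\subseteq B(0,N^\beta+L)$, so $\Gamma_U\subseteq\Lambda$. By \eqref{porous}, Proposition \ref{prop:refl} applies with the constant function $\rho=12L$, for which $w=2^{-J/2}(12L)^d\to0$. We take $u=M_r\wh f$, with $r$ from that proposition and $\wh f$ as in \eqref{hat}. In both cases
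\begin{equation}\label{uf}
\|\nabla u\|\le(1+o(1))\|\nabla f\| .
\end{equation}
Call $x$ \emph{regular} if $f$ and $u$ both oscillate by at most $\zeta$ on $B(x,\ell)$. By Lemma \ref{lem:osc}, the number of other sites is $O(\zeta^{-2}\ell^{2d}N^{d-2})=o(N^d)$. We claim that
\begin{equation}\label{level}
\alpha+f\ge h_*+a-u(x)-3\ve\ \text{ on $B(x,\ell)$, for every regular $x\in O$.}
\end{equation}
This is clear when $\alpha>h_*$. When $\alpha<h_*$, we have $\alpha+f\ge h-q$ and $h-\alpha=a-\ve$. So it suffices to show that
\begin{equation}\label{level2}
u(x)\ge h-\alpha+\max_{B(x,\ell)}q-2\zeta .
\end{equation}
If $q$ has a zero in $B(x,\ell)$, then $q\le\zeta$ on this ball, and \eqref{level2} follows from \eqref{hat}. Otherwise $\alpha+f<h$ on $B(x,\ell)$, and \eqref{level2} will follow once we know that $B(x,r)\subseteq U$.

To see this, let $t$ be the smallest element of $T$ such that $\alpha+f\le t$ on $B(x,\ell)$. Then $\psi\ge t-2\zeta$ on $O\cap B(x,\ell)$. This follows from the regularity of $x$ if $t>\min T$, and from (G1) if $t=\min T$. The set $O$ contains a self-avoiding path in $B(x,L^3)$ from $x$ to distance $L^3$. By (G2), fewer than $L$ of its sites lie outside $E^{\ge t}$, so it contains a $t$-long site $x'$. By \eqref{R} and (G2), $x'$ is connected to $\pi(x')$ in $E^{\ge t}\cap B(x',4L)$, a subset of $\{\psi-f\ge\alpha\}$. Hence $\pi(x')\in O$. For $y\in B(x,r)$, the sites $\pi(y)$ and $\pi(x')$ lie in $B(x,2r)$. So they are connected in $E^{\ge h}\cap B(x,8r)$, where $q>0$. By \eqref{stay}, $y\in U$. This proves \eqref{level}.

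\medskip
We now count the sites of $O$. Let $\cB$ be the collection of tiles that contain a regular site of $O$. For $B\in\cB$ choose such a site $x_B$, and set $t_B=h_*+a-u(x_B)-3\ve$. By \eqref{level}, every site of $O\cap B$ is $t_B$-long for $\psi$. By (G1) this forces $t_B<h_*+\ve$, so $u\ge a-5\ve\ge a/2$ on $B$. By \eqref{sob}, the tiles of $\cB$ have total volume at most $c(\alpha)N^d$. Moreover $\wt u\ge u(x_B)-\ve$ on $\ov B$, so (G3) gives
\[
(1-o(1))N^d\le\sum_{B\in\cB}\big(\theta(t_B-\ve)+\ve\big)|B|\le\int\theta(h_*+a-5\ve-\wt u)+c(\alpha)\,\ve N^d .
\]
The integrand vanishes unless $\wt u\ge a-5\ve$. The function $v=\frac a{a-6\ve}(\wt u-\ve)_+$ is Lipschitz with compact support, and $v\ge\wt u+5\ve$ wherever $\wt u\ge a-5\ve$. Thus $\int\theta(h_*+a-v)\ge(1-c(\alpha)\ve-o(1))N^d$. By \eqref{interp}, we also have $\frac1{4d}\int|\nabla v|^2\le(\frac a{a-6\ve})^2\,\frac12\|\nabla u\|^2$. Now \eqref{goal} follows from \eqref{scaling} and \eqref{uf}.
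\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:vol}]
Let $v$ satisfy the constraint in \eqref{kappa}. Replace it by the symmetric decreasing rearrangement of $v_+$. This preserves the constraint and the Lipschitz property, and does not increase $\int|\nabla v|^2$, see Chapters 2 and 3 of \cite{Bae}. Then $\Omega=\{v\ge a\}$ is a Euclidean ball centered at the origin. We denote its volume by $|\Omega|$, and note that $\int_\Omega\theta(h_*+a-v)\ge1$. Assume that $\ve|\Omega|\le\frac12$. Set $v'=(1+7\ve/a)v$, and
\[
F=-v'\ \text{ if $\alpha>h_*$},\qquad F=v'\wedge(2a+4\ve-v')\ \text{ if $\alpha<h_*$.}
\]
In both cases $F$ is Lipschitz with compact support, $|\nabla F|=|\nabla v'|$ almost everywhere, and
\begin{equation}\label{inside}
\alpha+F\le h_*+a-v-3\ve\quad\text{on $\Omega$.}
\end{equation}
Moreover $\alpha+F\ge h_*+2\ve$ on some sphere centered at the origin. One can take a sphere outside the support of $v$ in the first case, and a sphere where $v'=a+2\ve$ in the second. Let $N'=(1+\ve|\Omega|)N$ and $f(x)=\int_{[0,1]^d}F((x+y)/N')\,dy$. Then $f(x)=F(x/N')+O(1/N)$, and by Jensen's inequality
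\begin{equation}\label{cost}
\frac12\|\nabla f\|^2\le(N')^{d-2}\,\frac{(1+7\ve/a)^2}{4d}\int|\nabla v|^2 .
\end{equation}

Let $N$ be large, and let $\psi\in\cG_N$ satisfy $0\in\cC^h_\infty$. We claim that the cluster $O$ of the origin in $\{\psi-f\ge\alpha\}$ satisfies $N^d\le|O|<\infty$. It is finite by (G1), because $\alpha+f\ge h_*+\ve$ on an annulus of width of order $N$ inside $\Lambda$.

Next consider the tiles $B$ such that $\ov B$ contains a point $y_B$ of $N'\Omega$. Their union is connected and contains the origin. For each of them choose $t_B\in T$ within $\zeta$ of $h_*+a-v(y_B/N')-2\ve$. By \eqref{inside}, $\alpha+f\le t_B\le h$ within distance $12L$ of $B$. By \eqref{R} and (G2), each $t_B$-long site $x\in B$ is therefore connected to $\pi(x)$ in $\{\psi-f\ge\alpha\}$. By \eqref{pi}, $\pi(x)$ is connected to $\pi(0)=0$ in the same set. Since $t_B+\ve\le h_*+a-v(\cdot/N')$ on $\ov B$, (G3) gives
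\[
|O|\ge\sum_B\big(\theta(t_B+\ve)-\ve\big)|B|\ge(N')^d\big(1-\ve|\Omega|-o(1)\big)\ge N^d ,
\]
and the claim follows.

Write $A=\{n\le|\cC_0^\alpha|<\infty\}$. By the claim and Lemma \ref{lem:good}, $\IP[\varphi-f\in A]\ge\theta(h)-o(1)$. The function $f$ has finite support, so \eqref{CM} gives
\[
\IP[A]=\IE\big[\exp\{\cE(f,\varphi)-\tfrac12\|\nabla f\|^2\};\ \varphi-f\in A\big].
\]
The variable $\cE(f,\varphi)$ is centered with variance $O(N^{d-2})$. Hence $\log\IP[A]\ge-\frac12\|\nabla f\|^2-o(N^{d-2})$. We insert \eqref{cost}, let $\ve\to0$, and optimize over $v$.
\end{proof}

\begin{remark}
1) The proof does not use the continuity of $\theta$ at $h_*$.

\smallskip\noindent
2) The infimum in \eqref{kappa} can be restricted to radially decreasing functions. This suggests that a large finite cluster fills a Euclidean ball with a non-constant density. We have not proved such a shape theorem.

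\smallskip\noindent
3) Proposition \ref{prop:refl} does not depend on the model, but \eqref{iso} is specific to Gaussian measures. We do not know whether the analogues of Theorems \ref{thm:main} and \ref{thm:vol} hold for the vacant set of random interlacements.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bae} A.~Baernstein II. \emph{Symmetrization in Analysis}. Cambridge University Press, 2019.

\bibitem{Bor} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.}, 30:207--216, 1975.

\bibitem{BLM} J.~Bricmont, J.L.~Lebowitz and C.~Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Stat. Phys.}, 48:1249--1268, 1987.

\bibitem{CMN} A.~Chiarini, S.~Muirhead and M.~Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. Preprint, arXiv:2612.04062, 2026.

\bibitem{CN} A.~Chiarini and M.~Nitzschner. Entropic repulsion for the Gaussian free field conditioned on disconnection by level-sets. \emph{Probab. Theory Relat. Fields}, 177:525--575, 2020.

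\bibitem{DPR18} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez. The sign clusters of the massless Gaussian free field percolate on $\IZ^d$, $d\ge3$ (and more). \emph{Commun. Math. Phys.}, 362:513--546, 2018.

\bibitem{DPR22} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez. Cluster capacity functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Relat. Fields}, 183:255--313, 2022.

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.}, 172:839--913, 2023.

\bibitem{GRS} S.~Goswami, P.-F.~Rodriguez and F.~Severo. On the radius of Gaussian free field excursion clusters. \emph{Ann. Probab.}, 50:1675--1724, 2022.

\bibitem{HLP} G.H.~Hardy, J.E.~Littlewood and G.~P\'olya. \emph{Inequalities}. Second edition, Cambridge University Press, 1952.

\bibitem{Law} G.F.~Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

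\bibitem{Led} M.~Ledoux. Isoperimetry and Gaussian analysis. In \emph{Lecture Notes in Math.} 1648, 165--294. Springer, 1996.

\bibitem{Mui} S.~Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. arXiv:2302.06309, 2023.

\bibitem{Nit} M.~Nitzschner. Disconnection by level sets of the discrete Gaussian free field and entropic repulsion. \emph{Electron. J. Probab.}, 23, paper 105, 2018.

\bibitem{NS} M.~Nitzschner and A.-S.~Sznitman. Solidification of porous interfaces and disconnection. \emph{J. Eur. Math. Soc.}, 22:2629--2672, 2020.

\bibitem{PS} C.~Panagiotis and F.~Severo. Analyticity of Gaussian free field percolation observables. \emph{Commun. Math. Phys.}, 396:187--223, 2022.

\bibitem{RS} P.-F.~Rodriguez and A.-S.~Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Commun. Math. Phys.}, 320:571--601, 2013.

\bibitem{Szn15} A.-S.~Sznitman. Disconnection and level-set percolation for the Gaussian free field. \emph{J. Math. Soc. Japan}, 67:1801--1843, 2015.

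\bibitem{Szn19} A.-S.~Sznitman. On macroscopic holes in some supercritical strongly dependent percolation models. \emph{Ann. Probab.}, 47:2459--2493, 2019.

\bibitem{Szn23} A.-S.~Sznitman. On the cost of the bubble set for random interlacements. \emph{Invent. Math.}, 233:903--950, 2023.

\end{thebibliography}

\end{document}
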